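\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cg}{\mathsf C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\bm}{\mathbf m}

\begin{document}
\title{The survival exponent of a quantum particle among random traps on the cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum particle among absorbing traps is described by the equation $i\partial_tu=Au-i\gamma\xi u$, where $A$ is the adjacency operator of the lattice and $\xi$ is a field of independent Bernoulli variables. Its mean survival probability in dimension $d$ has been predicted to be a stretched exponential with exponent $d/(d+3)$. We show that on $\Z^3$ the exponent exists and equals $3/7$ rather than $1/2$. We also find the almost sure growth exponent of the longest lifetime in a large sample. The lower bounds come from arrangements of traps in a box of side $L$ which retain the particle for a time $L^{4-o(1)}$.
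\end{abstract}

\section{Introduction and main results}

\subsection{Overview and background}

We study the Schr\"odinger equation with random absorption,
\begin{align*}
i\partial_tu(t,x)&=Au(t,x)-i\gamma\,\xi(x)\,u(t,x)&&\text{for }t>0,\ x\in\Z^d,\\
u(0,x)&=\one_0(x)&&\text{for }x\in\Z^d,
\end{align*}
where $Af(x)=\sum_{y\sim x}f(y)$ and $\gamma>0$. The variables $\xi(x)\in\{0,1\}$ are independent with mean $p\in(0,1)$, and sites with $\xi(x)=1$ are called \emph{traps}. The probability that the particle has not been absorbed by time $t$ is
$$U(t)=\sum_x|u(t,x)|^2 .$$

For a random walk among traps, Donsker and Varadhan~\cite{DV} proved that the mean survival probability is $\exp\{-(c+o(1))t^{d/(d+2)}\}$. A ball of radius $L$ is free of traps with probability $e^{-cL^d}$, it loses mass at rate $L^{-2}$, and one optimises over $L$. A slow quantum particle is mostly reflected by an absorbing wall, which suggests the rate $L^{-3}$ instead. The resulting prediction
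\begin{equation}\label{pred}
-\log\E U(t)\asymp t^{d/(d+3)}
\end{equation}
is due to Parris~\cite{Pa} for $d=1$ and to Edwards and Parris~\cite{EP} in general. Krapivsky, Luck and Mallick~\cite[Section 7.2]{KLM} rederived it for the lattice model and evaluated the constant. Longhi~\cite{Lo1,Lo2} discusses the one-dimensional effect in photonic lattices. We are not aware of a rigorous determination of the exponent in dimension three.

The derivation of \eqref{pred} assumes that the slowest states sit in empty balls, with energies near the edge of the spectrum. There is no maximum principle to justify this, and adding traps may prolong survival. Moreover, \emph{every} arrangement of traps in a box of side $L$ has probability at least $e^{-CL^d}$. One therefore has to answer two questions.
\begin{itemize}
\item For how long can the best arrangement in such a box hold the particle?
\item Does a state with a long lifetime force slow decay at much later times, although the generator is not a normal operator?
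\end{itemize}
We answer both for $d=3$, and find that \eqref{pred} is false.

\subsection{Statement of results}

From now on $d=3$, and $p\in(0,1)$ and $\gamma>0$ are arbitrary. We write $H=A-i\gamma\xi$ and $B_n=[-n,n]^3\cap\Z^3$. Our main result is the following.

\begin{theorem}[Asymptotics of the mean survival probability]\label{main}
There is $c>0$ such that, for every $\eps>0$ and all large $t$,
$$\exp\{-t^{3/7+\eps}\}\le\E U(t)\le\exp\{-c\,t^{3/7}\}.$$
\end{theorem}

To describe a single sample, let $\xi_n$ equal $\xi$ on $B_n$ and $1$ elsewhere, put $H_n=A-i\gamma\xi_n$, and define the \emph{longest lifetime}
$$\tau_n=\inf\{t\colon\|e^{-itH_n}\|\le\tfrac12\}.$$

\begin{theorem}[Almost sure asymptotics of the longest lifetime]\label{surely}
With probability one,
$$\lim_{n\to\infty}\frac{\log\tau_n}{\log\log n}=\frac43 .$$
\end{theorem}

Both lower bounds rest on a deterministic statement about the energy $2$, which is a saddle value of the symbol of $A$.

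\begin{theorem}[Existence of dark states]\label{dark}
For every $\eps>0$ and all large $L$ there are a real function $\Psi$ supported in $B_L$, with $\|\Psi\|=1$, and a set $\cF\subset B_L$, such that $(A-2)\Psi=0$ on $\cF$ and
$$\sum_{x\notin\cF}\Big(|\Psi(x)|^2+|(A-2)\Psi(x)|^2\Big)\le L^{-4+\eps}.$$
\end{theorem}

\begin{remark}
The traps will be placed on the complement of $\cF$. The exponent $4$ is optimal, since with a larger one our proof of the lower bound in Theorem~\ref{main} would contradict the upper bound.
\end{remark}

\section{Proof of the main results}

\subsection{Overview}

A state which is absorbed at rate $\delta^2$ has its energy spread over a window of width $O(\delta)$. In Section~\ref{upper} we show that such a state occupies at least $c\delta^{-3/2}$ sites, and that it is exponentially unlikely in this number that it can avoid the traps. This gives the upper bounds.

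In Section~\ref{eigen} we show that a dark state yields an eigenvalue close to the real axis, possibly for a different arrangement of traps in the same box.

Most of the work goes into Theorem~\ref{dark}. At energy $2$, suitable traps guide exact solutions along the body diagonals and along the coordinate axes. The cross-section of an axial beam is described by a set of positive and negative unit charges, which determine its losses. The amplitude of the beam is large if charges of equal sign are grouped together. It is small if the signs are finely mixed, and only then can the beam be cut off cheaply. In Section~\ref{cages} we describe networks in which axial beams are converted into diagonal ones and back. In Section~\ref{mixing} we use a bounded number of conversions to mix the charges. Section~\ref{synth} turns this into a function on the lattice, and Sections~\ref{pfsurely} and~\ref{pfmain} deduce Theorems~\ref{surely} and~\ref{main}.

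\subsection{Auxiliary results}

We use the following known facts.
\begin{itemize}
\item[(F1)] For each integer $n$ there is $\nu\ge0$ such that the Bessel function satisfies $|J_n(s)|\le s^{-1/4}|s-\nu|^{-1/4}$ for all $s>0$; see~\cite{Kr}.
\item[(F2)] If $X_k$ are independent centred Hermitian $n\times n$ matrices, and $X_k^2\le Y_k^2$ for deterministic Hermitian $Y_k$, then $P(\|\sum X_k\|\ge s)\le2n\exp\{-s^2/(8\|\sum Y_k^2\|)\}$; see~\cite[Theorem 1.3]{Tr}.
\item[(F3)] If a vector with independent coordinates in $[0,1]$ lies in a convex set with probability at least $\frac12$, then its Euclidean distance from this set exceeds $r$ with probability at most $2e^{-r^2/4}$; see~\cite{Ta}.
\item[(F4)] If $H$ is bounded, $\operatorname{Im}H\le0$ and $\|(H-E)f\|\ge\kappa\|f\|$ for all $f$ and all real $E$, then $\|e^{-itH}\|\le e^{\pi/2-\kappa t}$ for $t\ge0$; see~\cite[Theorem 1.3]{We}.
\item[(F5)] (Schottky's theorem~\cite{Ah}.) If $g$ is holomorphic in the unit disc and omits $\pm1$, then $\log^+|g(z)|\le C(1+\log^+|g(z_0)|)$ whenever $|z|,|z_0|\le\frac12$.
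\end{itemize}

We also note a consequence of the exponential series. Suppose that $H'$ is an operator of the same form as $H$, on $\Z^3$ or on a discrete torus containing $B_{n+1}$, with the same traps in $B_n$. Then $H^k\one_0=H'^k\one_0$ for $k\le n$, and hence
\begin{equation}\label{speed}
\big|U(t)-\|e^{-itH'}\one_0\|^2\big|\le e^{-t}\qquad\text{if }n\ge C_0t\text{ and }t\ge1,
\end{equation}
where $C_0$ depends only on $\gamma$.

\subsection{Upper bounds}\label{upper}

The first lemma is an uncertainty principle, proved by the kernel splitting of Tomas~\cite{To}. Uncertainty principles were used for Lifshitz tails at degenerate band edges by Klopp and Wolff~\cite{KW}. For $E\in\R$ and $\delta>0$ let
$$\Pi=\big(1+\delta^{-2}(A-E)^2\big)^{-1/2}.$$

\begin{lemma}[Spreading]\label{spread}
For all finite $S\subset\Z^3$ and $\eta>0$,
$$\|\Pi\one_S\Pi\|\le\eta+C\eta^{-1/2}\delta^{3/2}|S|.$$
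\end{lemma}

\begin{proof}
The left side equals $\|\one_S\Pi^2\one_S\|$, and
$$\Pi^2=\frac\delta2\int_\R e^{-\delta|s|}e^{is(A-E)}\,ds .$$
The range $|s|\le\eta/\delta$ contributes an operator of norm at most $\eta$. The kernel of $e^{isA}$ has modulus $\prod_j|J_{x_j-y_j}(2s)|$. By (F1) and a dyadic decomposition, $\int_T^\infty|J_n(2s)|^3ds\le CT^{-1/2}$ uniformly in $n$. H\"older's inequality therefore bounds the kernel of the remaining part by $C\delta(\delta/\eta)^{1/2}$.
\end{proof}

\begin{proposition}\label{decay}
There is $c>0$ such that, for all small $\delta$ and all $n\ge1$, with probability at least $1-n^3\exp\{-c\delta^{-3/2}\}$,
$$\|e^{-itH_n}\|\le e^{\pi/2-c\delta^2t}\qquad\text{for all }t\ge0.$$
\end{proposition}

\begin{proof}
Fix $E$ and a box $B$ of radius $\lceil\delta^{-2}\rceil$. Consider the convex function
$$\Gamma(\zeta)=\|\Pi(\zeta-p)\one_B\Pi\|,\qquad\zeta\in[0,1]^B.$$
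Lemma~\ref{spread} with $\eta=\delta$ gives $\|\Pi\one_{\{x\}}\Pi\|\le C\delta$, so that $\|\sum_{x\in B}(\Pi\one_{\{x\}}\Pi)^2\|\le C\delta$. These operators act on a space of dimension $|B|$. By (F2), $\Gamma(\xi)\le p/8$ with probability at least $\frac12$.

By (F3), outside an event of probability $2e^{-r^2/4}$ we can write $\xi=\zeta+w$ on $B$, with $\Gamma(\zeta)\le p/8$, $|w|\le1$ and $\|w\|_2\le r$. The set $S=\{|w|>p/8\}$ has at most $64r^2/p^2$ elements. Take $r^2=c\delta^{-3/2}$ with $c$ small. Then Lemma~\ref{spread} gives $\|\Pi\one_S\Pi\|\le p/4$, and so $\Gamma(\xi)\le p/2$. Testing this on $\Pi^{-1}f$, for $f$ supported in $B$, we get
\begin{equation}\label{local}
\|f\|^2\le\tfrac2p\|\xi_nf\|^2+\delta^{-2}\|(A-E)f\|^2 .
\end{equation}
This inequality is trivial if $B$ misses $B_n$. By a union bound, with the probability stated in the proposition it holds for all boxes $B$ and all $E\in\delta^2\Z\cap[-7,7]$.

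Choose $\theta$ supported in one box, with $\sum\theta^2=1$ and $\sum|\nabla\theta|^2\le C\delta^4$. For any $f\in\ell^2(\Z^3)$ apply \eqref{local} to $\theta(\cdot-y)f$ and sum over $y$. The commutators contribute $O(\delta^2)\|f\|^2$, as does a change of $E$ by at most $\delta^2$. Thus
$$\|f\|^2\le C\|\xi_nf\|^2+C\delta^{-2}\|(A-E)f\|^2$$
for $|E|\le7$, and this is obvious for $|E|>7$.

Now let $\|f\|=1$ and $g=(H_n-E)f$. Taking imaginary parts gives $\gamma\|\xi_nf\|^2\le\|g\|$, and hence $\|(A-E)f\|^2\le2\|g\|^2+2\gamma\|g\|$. It follows that $\|g\|\ge c\delta^2$, and (F4) applies.
\end{proof}

\subsection{From dark states to eigenvalues}\label{eigen}

In this section $\xi$ is deterministic, and the lattice may be replaced by a discrete torus containing $B_{L+2}$.

\begin{lemma}[Dark states make the resolvent large]\label{large}
Let $\Psi$ and $\cF$ be as in Theorem~\ref{dark}, and let the traps in $B_{L+1}$ be the sites outside $\cF$. If $H-2$ is invertible, then $|\langle\Psi,(H-2)^{-1}\Psi\rangle|\ge cL^{4-\eps}$.
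\end{lemma}

\begin{proof}
The function $s=(H-2)\Psi$ is supported on traps, and $\|s\|^2\le CL^{-4+\eps}$. Let $\phi=(H-2)^{-1}\Psi$. As the matrix $H$ is symmetric,
$$1=\sum_xs(x)\phi(x)\le\|s\|\,\|\xi\phi\|.$$
On the other hand, $\gamma\|\xi\phi\|^2=|\operatorname{Im}\langle\Psi,\phi\rangle|$.
\end{proof}

A large resolvent does not by itself imply a nearby eigenvalue. It does if we are allowed to rearrange the traps.

\begin{lemma}[Absence of eigenvalues makes the resolvent small]\label{small}
On a torus, fix the traps outside $B_{L+1}$, and let $0<r\le\frac12$. Suppose that no arrangement of traps in $B_{L+1}$ gives $H$ an eigenvalue in the disc $|z-2|<r$. Then, for every arrangement and every unit vector $f$ supported in $B_L$,
$$|\langle f,(H-2)^{-1}f\rangle|\le Cr^{-1}\log(L/r),$$
where $C$ depends only on $\gamma$.
\end{lemma}

\begin{proof}
Let $G=(H-z)^{-1}$. Switching the value of $\xi(x)$ adds $\theta_x=\pm i\gamma$ to a diagonal entry of $H$. Put $M=G+\operatorname{diag}(1/\theta_x)$, which is symmetric. Switching all sites of $Y\subset B_{L+1}$ multiplies $\det(H-z)$ by $\det M_Y\prod_{x\in Y}\theta_x$. Hence the principal minors $\det M_Y$ have no zeros in the disc. For $x\ne y$ in $B_{L+1}$ the function
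$$g=M_{xy}\big/\sqrt{M_{xx}M_{yy}}$$
is therefore holomorphic there and omits $\pm1$.

Switching $x$ replaces $\gamma|M_{xx}|$ by its reciprocal. At $z_0=2+ir/2$ we have $\|G\|\le2/r$ for all arrangements, so $|M_{xx}|\ge cr$ and $|g|\le Cr^{-2}$. By (F5),
$$|g(z)|\le r^{-C}\qquad\text{for }|z-2|\le r/2 .$$
Fix such a $z$, and write $\alpha\approx\beta$ if $r^C\le|\alpha/\beta|\le r^{-C}$. Switching $y$ multiplies $M_{xx}$ by $1-g^2$. As the same bound applies to switching back, $1-g^2\approx1$. Switching sites one at a time, we obtain $\det M_Y\approx\prod_{y\in Y}M_{yy}$ for $|Y|\le7$.

We claim that $|M_{xx}|\le r^{-C}$ for $x\in B_L$. We may assume $\gamma|M_{xx}|\ge1$. Let $Y$ consist of $x$ and its neighbours. By switching some neighbours, which changes $M_{xx}$ by a factor $\approx1$, we can arrange that $|M_{yy}|\ge r^C$ on $Y$. The matrix $M_Y$, normalised symmetrically to have unit diagonal, has entries at most $r^{-C}$ and determinant $\approx1$. By Cramer's rule,
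$$|(M_Y^{-1})_{xy}|\le r^{-C}|M_{xx}|^{-1/2}.$$
The column $\omega$ of $H-z$ at $x$ is supported in $Y$. It satisfies $G\omega=\one_x$, so $M_Y\omega$ is bounded, and $|\omega_x|\ge1$. Hence $1\le r^{-C}|M_{xx}|^{-1/2}$, as claimed.

It follows that $|\langle f,Gf\rangle|\le e^\Xi$ for $|z-2|\le r/2$, where $\Xi=C\log(L/r)\ge8$. We finish as in the semiclassical maximum principle of Tang and Zworski~\cite{TZ}. Let $\eta=r/\Xi$, and consider the lower half-disc with centre $2+i\eta$ and radius $r/4$. On its diameter $\|G\|\le1/\eta$, and its arc has harmonic measure $O(\eta/r)$ at the point $2$. So $|\langle f,Gf\rangle|\le C/\eta$ at $z=2$.
\end{proof}

\subsection{Networks of cages}\label{cages}

Let $W$ be the group of order $24$ which permutes the coordinates $(X,Y,Z)$ and changes an even number of signs. The \emph{nodes} are the points $w(9,1,3)$, $w\in W$. Join each node by \emph{edges} to its images under the four reflections with roots $(1,0,\pm1)$ and $(0,1,\pm1)$. The four \emph{cages} are the images of this graph under the maps
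$$\cg_1^\pm\colon\ x=(X+Y,\;Z,\;\pm(X-Y)),\qquad\cg_2^\pm\colon\ x=(X+Y,\;X-Y,\;\pm Z).$$
Each node of a cage has one edge parallel to each of the four body diagonals.

We give every node a \emph{type} $j\in\{1,2\}$. In $\cg_1^\pm$ the type is $2$ exactly if $x_1>x_2$. In $\cg_2^\pm$ it is $1$ exactly if $Y\in\{1,3,-9\}$. In both cases
\begin{equation}\label{type}
\text{the type depends only on }x_1-x_2 .
\end{equation}
A node of type $j$ emits a \emph{ray} in direction $\operatorname{sign}(x_j)e_j$. The cross-section of the ray has coordinates $(x_\perp,x_3)$, where $x_\perp=x_{3-j}$. Nodes with $x_j>0$ are \emph{outlets}. The node $(X,Y,Z)=(-9,3,-1)$, whose ray has direction $-e_1$, is the \emph{inlet}.

Introduce the coordinates
$$h=X,\qquad a=X+Z,\qquad b=X+Y+Z,$$
and the cone $K=\{h,a,b\ge0\}$. The \emph{frame} of the node $w(9,1,3)$ is the map $w$ followed by the map defining the cage. The cone $K$ contains every vector of $\{0,\pm1\}^3$, in the coordinates $(X,Y,Z)$, which has at most two nonzero entries and positive scalar product with $(9,1,3)$. Hence
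\begin{equation}\label{cone}
\text{in the frame of a node, its ray points into $K$ and its edges into $-K$.}
\end{equation}

The \emph{projection} at a node is its frame followed by $x\mapsto(x_\perp,x_3)$. At the inlet, where $w(X,Y,Z)=(-X,Z,-Y)$, it is
\begin{equation}\label{inlet}
(h,a,b)\mapsto(a-b,\mp a)\ \text{ for }\cg_1^\pm,\qquad(h,a,b)\mapsto(-a,\pm(a-b))\ \text{ for }\cg_2^\pm .
\end{equation}
Thus $(a,b)$ are coordinates on the cross-section of the inlet. We call a vector, or the line it spans, \emph{falling} for the cage if $ab<0$. By \eqref{inlet}, a line is falling for one of the four cages exactly if it is \emph{oblique}, that is, neither an axis nor a diagonal of the $(x_\perp,x_3)$-plane.

Each of $\cg_1^+$ and $\cg_1^-$ has the following six outlets.
$$\begin{array}{c|c|c|c|c}
&\text{type}&\text{position}&\text{projection}&\text{kernel}\\\hline
O_1^\pm&2&(10,3,\pm8)&(h-a+b,\ \pm(h+a-b))&(0,1,1)\\
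O_2^\pm&2&(12,1,\pm6)&(a,\ \pm(2h-a))&(0,0,1)\\
O_3^\pm&1&(4,9,\pm2)&(h,\ \pm(2a-b-h))&(0,1,2)
\end{array}$$
The outlets of type $1$ of $\cg_2^+$ have $(x_\perp,x_3)$ equal to
\begin{equation}\label{list}
(-4,-9),\quad(-2,9),\quad(2,9),\quad(6,1),\quad(8,3).
\end{equation}
Passing to type $2$, or to $\cg_2^-$, reverses $x_3$. In no cage is the kernel at an outlet the $h$-axis, as this would require a node of type $j$ with $x_j=6$.

A \emph{tree} is built from a root cage by attaching further cages to outlets. To attach a cage we dilate and translate it so that its inlet lies on the ray of the outlet, first interchanging $x_1$ and $x_2$ if this ray has direction $e_2$. The two rays are replaced by the segment between the nodes.

The following attachments are \emph{admissible}. The outlets $O_2^\pm$ and $O_3^\pm$ are \emph{free} and accept any cage. The outlet $O_1^\pm$ accepts only $\cg_1^\pm$. The outlets \eqref{list} accept only $\cg_1^-,\cg_1^+,\cg_1^+,\cg_1^-,\cg_1^+$ respectively, and these signs are reversed along with $x_3$. The rays of unused outlets are cut to finite length.

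\begin{lemma}[Avoiding crossings]\label{embed}
Every finite admissible tree can be placed, with integer nodes, so that each axial segment or ray meets the rest of the tree only at its nodes.
\end{lemma}

\begin{proof}
The nodes of a cage lie on an ellipsoid, with the edges inside and the rays outside. Nodes at the same level $x_3$ have the same $|x_1|$ and $|x_2|$. So the claim holds for a single cage.

Treat the outlets depth first, taking those of one cage and one type in order of increasing $x_\perp$. Call the rays of the other untreated outlets \emph{pending}. We maintain the following properties of the outlet being treated.
\begin{itemize}
\item[(i)] If it is free, there is no pending ray at its level, and no parallel pending ray with the same value of $x_\perp+x_3$ or of $x_\perp-x_3$.
\item[(ii)] If it accepts only $\cg_1^\pm$, no parallel pending ray has the same value of $x_\perp\mp x_3$. Those with the same value of $x_3$ or of $x_\perp\pm x_3$ have larger $x_\perp$.
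\end{itemize}
For rays of the same cage, this is read off from the table and from \eqref{list}.

Say the ray has direction $e_1$. Dilate the new cage by a large integer $\lambda$ and put its inlet at distance $100\lambda$. The values of $x_3$ and $x_2\pm x_3$ at a new node then either equal those at the inlet or are of order $\lambda$, and $x_1\pm x_3$ is of order $\lambda$. Now $\cg_1^\pm$ has no outlet at the level of its inlet, and no outlet of type $1$ with the inlet's value of $x_2\pm x_3$. The cages $\cg_2^\pm$ are used only at free outlets. So older pending rays cannot violate (i) or (ii) for the new outlets.

For large $\lambda$, the only older object that a new edge can meet is a parallel pending ray which shares $x_2+x_3$ or $x_2-x_3$ with the inlet. In case (i) there is none. In case (ii) such a ray has smaller $\pm x_3$ than the inlet, whereas the inlet minimises $\pm x_3$ over $\cg_1^\pm$.

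A new ray can meet older objects only at the level of the inlet. In $\cg_1^\pm$ the only other ray at this level starts on the line of the inlet and has direction $-e_2$. It is harmless by (i) and (ii). In $\cg_2^\pm$ the three other rays at this level stay at distance of order $\lambda$ from all older objects except pending rays, and (i) applies.
\end{proof}

Let $I$ be a finite index set. A \emph{pattern} is an injective map from $I$ to a cross-section. Given a pattern $(a,b)$ at the inlet of a cage, a \emph{face} is a choice of heights $h\colon I\to\R$ such that
\begin{equation}\label{anti}
\begin{gathered}
\text{the difference of the points $(h,a,b)$ at two distinct indices}\\
\text{has both a positive and a negative coordinate.}
\end{gathered}
\end{equation}
By \eqref{cone}, a face projects to a pattern at every outlet, and this pattern is passed on to the next cage. A \emph{flat} face, $h=-\alpha a-\beta b$ with positive rational $\alpha,\beta$, always satisfies \eqref{anti}. It maps the cross-section of the inlet to that of each outlet by a linear isomorphism.

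\begin{lemma}[Turning a line]\label{turn}
Given an outlet and a rational line in its cross-section, one can attach a finite, possibly empty, admissible tree with flat faces such that, at each unused outlet, the image of the line is falling for some admissible cage.
\end{lemma}

\begin{proof}
We are finished at a free outlet whenever the line is oblique. Otherwise choose an admissible cage $\cg_1^\pm$. If the line is not falling for it, then it is spanned by $(a,b)$ with $a,b\ge0$, and has slope $\sigma=b/a\in[0,\infty]$. Attach the cage, with a flat face giving $(a,b)$ a small height $-\eta<0$.

We read off the images from the table and \eqref{inlet}. At $O_2^\pm$ the image is oblique unless $\sigma=\infty$, in which case its next slope is $1$. At $O_3^\pm$ it is oblique unless $\sigma=2$, in which case its next slope is $0$ for one of $\cg_1^\pm$. At $O_1^\pm$ its next coordinates are $(\eta+b-a,2\eta)$. This vector is falling if $\sigma<1$, has slope $2$ if $\sigma=1$, and has slope in $(0,1)$ if $\sigma>1$.

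So every unfinished branch moves strictly to the right in the list $\{\infty\}$, $\{1\}$, $(1,\infty)$, $[0,1)$, and the procedure stops after at most four generations.
\end{proof}

\subsection{Rearranging the charges}\label{mixing}

Fix an integer $N\ge4$, let $R\to\infty$ through the integers, and put $L=R^{N+4}$. Implied constants may depend on $N$, and \emph{fixed} means rational and independent of $R$. Our index set is
$$I=\{0,1\}^{\mathcal S}\times\{0,1\}^{\mathcal T}\times\big(\{0,\dots,R-1\}^2\big)^N .$$
We call its coordinates \emph{screening bits}, \emph{travelling bits} and \emph{digits} $i_1,\dots,i_N$. A map on $I$ has \emph{step} $g$ in a bit if changing this bit from $0$ to $1$ always adds $g$.

\begin{proposition}\label{mix}
There are a finite admissible tree and finite sets $\mathcal S,\mathcal T$, depending only on $N$, such that for large $R$ one can choose a pattern at the root inlet and a face in each cage with the following properties.
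\begin{itemize}
\item[(a)] All faces take values in $2\Z^3$ and have size $o(L)$.
\item[(b)] At each node, represent the five incident directions by vectors $(\pm1,\pm1,\pm1)$ and $\pm2e_j$. For each of the ten pairs of these vectors there is a separate bit in which the face, mapped by the frame of the node, has a step in the integer span of the pair.
\item[(c)] At each unused outlet the pattern has steps of length $O(R^2)$ in two bits, one along each diagonal of the cross-section.
\item[(d)] For some $\ell$ with $R^N\le\ell=o(L)$, the $R^{2N}$ points of the root pattern with all bits zero form a set of diameter $o(\ell)$, at distance $\gtrsim\ell$ from all other points.
\end{itemize}
\end{proposition}

The steps of the travelling bits are long at the root and short at the unused outlets. On their way they have to pass the scales of all the digits, and they do so one digit at a time.

\begin{proof}
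\emph{The tree.} Each branch runs through stages $n=N,\dots,1$. A stage consists of a first cage, a turning tree, a second cage, another turning tree, and a third cage, which is an admissible $\cg_1^\pm$. The first cage is any admissible one. The turning trees are attached to every outlet by Lemma~\ref{turn}, applied to the image of the $h$-axis. We choose each second cage so that the turned line is falling for it. At the third cage the turned line is oblique. After the last stage, attach turning trees for the image of the plane $h=0$, which is a line by the table.

Assign two travelling bits to each unused outlet, and number them by distinct positive integers $k$. Such a bit is \emph{live} at a cage if its outlet descends from that cage. Assign one screening bit to each pair of directions at each node.

\smallskip
\emph{Scales.} Put
$$Q=\lceil\log R\rceil,\qquad\rho=Q^3R,\qquad\ell_n=QR\rho^n .$$
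The \emph{spacing} of a map is the least distance between its values at distinct arguments. We show inductively that the pattern entering stage $n$ is a sum of three layers, which depend on disjoint groups of coordinates.
\begin{itemize}
\item The \emph{low} layer is $\sum_{j\le n}\rho^j\Theta i_j$, with $\Theta$ a fixed invertible matrix.
\item The \emph{middle} layer is linear in some travelling bits, including all live ones. It has spacing $\gtrsim\ell_n$ and size $O(\rho\ell_n)$. The step of a live bit $k$ is $2^k\ell_ng$, with a common fixed falling vector $g$.
\item The \emph{top} layer depends on the other coordinates. It has spacing $\gtrsim\rho^{n+3}$ and size $O(\rho^{N+3})$.
\end{itemize}
At the root take $\Theta=1$ and $g=(-1,1)$. Give the screening bits steps $\rho^{N+3}\sigma_s$, for fixed vectors $\sigma_s$ with distinct subset sums, to be chosen at the end.

Consider stage $n$, and write $\ell=\ell_n$ and $m=\rho^{n+2}$. In its three cages we define heights term by term. Any term not mentioned receives the height $-a-b$.

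\smallskip
\emph{The first two cages.} In either cage, call the bits of the middle layer which are not live \emph{stale}. Let $\lambda$ be a linear form in $(a,b)$ with positive coefficients which vanishes on $g$. Rank the configurations of stale bits as $1,2,\dots$, in nondecreasing order of the value of $\lambda$ on their contribution. This contribution receives the height
$$-Q^2Rm\cdot\text{rank}\ \text{ in the first cage},\qquad-QRm\cdot\text{rank}\ \text{ in the second},$$
and is afterwards counted in the top layer. A live bit $k$ receives the height step $2^k\ell\tau_k$, with $\tau_k=O(1)$.

Follow an outlet and a branch of the next turning tree. The resulting linear map sends $(1,0,0)$ and $(0,g)$ to fixed vectors $e$ and $e'$. These are independent, because the kernel is spanned by a vector of $K$ off the $h$-axis, and $g$ is falling. The step of bit $k$ becomes
\begin{equation}\label{step}
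2^k\ell\,(\tau_ke+e').
\end{equation}
Looking at the $e'$-component, we see that the new middle layer has spacing $\gtrsim\ell$, and its size is $O(\ell)$. On arrival at a second cage $e$ is falling. So a common large fixed value of $\tau_k$, for the bits which are live there, makes their steps again of the form $2^k\ell g$ with $g$ fixed and falling. The values $\tau_k$ in the second cage are chosen below.

We now move the digit $i_n$ upwards. In the first cage write
$$\Theta i_n=\big(k_1(1,0)+k_2(-1,1)\big)/C,$$
with a fixed $C>0$ and integers $k_1,k_2=O(R)$, which determine $i_n$. Give this digit the height $-mk_1$. At the second cage its contribution is
$$k_1\big(-me+O(\rho^n)\big)+k_2\rho^ne'',$$
with $e''\ne0$ fixed. Give the second summand the height $\pm mk_2$, with the sign for which $(\pm1,e'')$ has coordinates of both signs.

To check \eqref{anti} in both cages, take two distinct indices and use the first of the following cases that applies.
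\begin{enumerate}
\item The top layers differ. Their difference has coordinates of both signs, of size $\gtrsim Q^3Rm$ in the first cage and $\gtrsim Q^2Rm$ in the second. All other terms are smaller by a factor of order $Q$.
\item We are in the second cage and $k_1$ differs. Then the difference in $(a,b)$ is falling, since $e$ is falling and $\ell=o(m)$.
\item The middle layers differ. The difference in $(a,b)$ is then theirs up to $o(\ell)$, and has size $\gtrsim\ell$. If the stale bits agree, it is falling. If not, say the rank increases. Then $h$ decreases, while $\lambda(a,b)$ decreases by at most $o(\ell)$, so $a$ or $b$ increases.
\item We are in the first cage and $k_1$ differs. Then $h$ and $a+b$ change in opposite directions.
\item We are in the second cage and $k_2$ differs. The difference is a nonzero multiple of $(\pm m,\rho^ne'')$, up to $o(\rho^n)$, and our choice of sign applies.
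\item In the remaining case the difference is nonzero and satisfies $h+a+b=0$.
\end{enumerate}
At each outlet of the second cage, the coefficients of $k_1$ and $k_2$ are $m(f_1+o(1))$ and $m(f_2+o(1))$ for fixed vectors $f_1,f_2$. These are independent, by the argument given for $e$ and $e'$. We may therefore count $i_n$ in the top layer, whose spacing is now $\gtrsim m=\rho^{(n-1)+3}$.

\smallskip
\emph{The third cage.} In the second cage we take $\tau_k=\tau'_k+\tau''_k/\rho$ with $\tau'_k,\tau''_k$ fixed. By \eqref{step}, each bit of the middle layer reaches the third cage with step
$$2^k\ell\,(d_k+\tau''_ke/\rho),\qquad d_k=\tau'_ke+e' .$$
Give it the height step $-2^k(\ell/\rho)\,\eta_k$, where $\eta_k$ is the sum of the coordinates of $d_k$.

If the top layers of two indices differ, or if only the low layers do, then \eqref{anti} holds as before. Otherwise the difference of the vectors $(\rho h,a,b)$ has size $\gtrsim\ell$ and coordinate sum $o(\ell)$. So the difference in $(h,a,b)$ has coordinates of both signs, of size $\gtrsim\ell/\rho=\ell_{n-1}$. This proves \eqref{anti}. By \eqref{cone}, it also shows that the outgoing middle layers have spacing $\gtrsim\ell_{n-1}$. Their size is $O(\rho\ell_{n-1})$.

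Consider the third cage and its outlet on the route of bit $k$, and let $(0,d)$ be the kernel in the table. As $e$ is oblique and $d$ is not, we can choose $\tau'_k$ so that $d_k$ is a nonzero multiple of $d$. Then $\eta_k\ne0$, and the outgoing step is the projection of
$$2^k\ell_{n-1}\,(-\eta_k,\ \tau''_ke).$$
By the choice of $\tau''_k$, this step can be given any rational direction except the image of the plane $h=0$. If $n>1$, we choose a direction which is falling for the next cage, the same for all bits which are live there. This completes the induction. If $n=1$, the excluded direction is oblique at the unused outlet of bit $k$. So we can make the step arrive there along either diagonal. As $\ell_0=QR$, this gives (c).

\smallskip
\emph{Conclusion.} The steps of the screening bits are transported by fixed isomorphisms, and in each cage they are lifted to a fixed plane. This plane meets the plane spanned by a given pair of directions in at least a rational line. Choose $\sigma_s\ne0$ so that the step of bit $s$ arrives on this line, and rescale these vectors to have distinct subset sums.

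All coordinates have bounded denominators and are $O(\rho^{N+3})=o(L)$. Multiplying everything by a fixed integer gives (a) and (b). Property (d) holds with $\ell=\ell_N$.
\end{proof}

\subsection{Proof of the existence of dark states}\label{synth}

\emph{The equation.} Let $\Lambda$ be the lattice of sites whose three coordinates have the same parity. Its other cosets in $\Z^3$ are $\Lambda+e_j$, $j=1,2,3$. For $\psi=(\psi_1,\psi_2,\psi_3)$, with $\psi_j$ supported on $\Lambda+e_j$, put
$$\Psi(x)=\sum_j(-1)^{x_j}\psi_j(x).$$
We identify a function $f$ with the formal series $\sum f(x)z^x$, and write $c_j=z_j+z_j^{-1}$ and $\partial_j=z_j-z_j^{-1}$. Up to sign, $(A-2)\Psi$ equals $\sum_jc_j\psi_j$ on $\Lambda$ and $(\cM\psi)_j$ on $\Lambda+e_j$, where
$$\cM=\begin{pmatrix}2&c_3&c_2\\c_3&2&c_1\\c_2&c_1&2\end{pmatrix}.$$

The $j$th column $\bm_j$ of the adjugate of $\cM$ has entries $(\bm_j)_j=-\partial_j^2$ and $(\bm_j)_i=c_ic_j-2c_k$, where $\{i,j,k\}=\{1,2,3\}$. Let $v$ range over the four vectors in $\{\pm1\}^3$ with $v_1v_2v_3=1$. Then
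\begin{gather}
\cM\bm_j=De_j,\qquad D=\det\cM=-2\prod_v(1-z^v),\label{det}\\
(\bm_j)_i\equiv-v_iv_j\,\partial_i\partial_j\pmod{1-z^v}\qquad\text{for all }i,j,\label{rank}\\
\sum_ic_i(\bm_j)_i=-\frac D2\Big(c_j+\partial_j\sum_v\frac{v_j}{1-z^v}\Big).\label{sigma}
\end{gather}
Here \eqref{rank} follows by substitution. For the other two take $j=3$ and put $D_\pm=c_3-z_1z_2^{\pm1}-z_1^{-1}z_2^{\mp1}$. Expanding gives
$$D=-2D_+D_-,\qquad\sum_ic_i(\bm_3)_i=c_3D_+D_--\partial_3^2(D_++D_-),$$
$$D_\pm=z_3^{\mp1}\prod_{v_3=\pm1}(1-z^v),\qquad\frac{\partial_3}{D_\pm}=\pm\Big(1-\sum_{v_3=\pm1}\frac1{1-z^v}\Big).$$

\smallskip
\emph{The charges.} Place the tree of Proposition~\ref{mix} as in Lemma~\ref{embed}, with all nodes in $\{x_1,x_2>0\}$. Stop the negatively directed rays at the planes $x_1=0$ and $x_2=0$, add the three mirror images in these planes, and dilate by $2L$. We obtain a network of diameter $O(L)$. Each axial segment joins two nodes, unless it belongs to an unused outlet.

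Let $\operatorname{sgn}(\iota)$ be $-1$ to the power of the sum of the bits of $\iota\in I$. Consider a node $\nu$ of the original tree, with group element $w$ and ray parallel to $e_j$. Let $F_\nu$ be the face of its cage, mapped by the frame and translated to $\nu$, and put
$$f_\nu=\pm(-1)^j\det(w)\sum_{\iota\in I}\operatorname{sgn}(\iota)\,z^{F_\nu(\iota)},$$
where the sign $\pm$ depends only on the cage. On reflection in $x_i=0$, we reflect $f_\nu$ and change its sign if $j=i$. The signs of the cages can be chosen successively so that
\begin{equation}\label{link}
f_\nu+f_{\nu'}\equiv0\pmod{1-z_j^2}
\end{equation}
whenever $\nu$ and $\nu'$ are joined by an axial segment. If they are joined by an edge parallel to $v$, and their rays are parallel to $e_j$ and $e_{j'}$, then
\begin{equation}\label{edge}
v_jf_\nu+v_{j'}f_{\nu'}\equiv0\pmod{1-z^v}.
\end{equation}
Indeed, corresponding points of the two faces differ by multiples of $v$, and the determinants are opposite. If $v_1=v_2$ then $j=j'$ by \eqref{type}, and otherwise $(-1)^jv_j$ does not depend on $j\in\{1,2\}$. This cancellation along lines is that of the switching components of discrete tomography.

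\smallskip
\emph{One node.} Let $d$ range over the five vectors in Proposition~\ref{mix}(b), oriented away from $\nu$. By (b), $f_\nu$ has a factor in the ideal $(1-z^d,1-z^{d'})$ for each of the ten pairs $\{d,d'\}$. When the product of these factors is expanded, every term is divisible by at least four of the five polynomials $1-z^d$. Hence
\begin{equation}\label{partial}
\frac{f_\nu}{\partial_jD}=\sum_d\frac{q_{\nu,d}}{1-z^d},
\end{equation}
with real Laurent polynomials $q_{\nu,d}$ supported on $\Lambda+e_j$, within distance $o(L)$ of $\nu$. Define
$$\phi_\nu=\sum_dq_{\nu,d}\sum_{n\ge0}z^{nd},\qquad\psi^\nu=\bm_j\phi_\nu,\qquad s_\nu=D\phi_\nu .$$

\begin{lemma}[The solution at a node]\label{node}
We have $\cM\psi^\nu=s_\nu e_j$, and the following hold.
\begin{itemize}
\item[(i)] If $\omega=\pm e_j$ is the direction of the ray, then $s_\nu=\pm f_\nu\sum_{n\ge0}z^{(2n+1)\omega}$. In particular $|s_\nu|\le1$.
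\item[(ii)] The supports of $s_\nu$ and $\psi^\nu_j$ are disjoint.
\item[(iii)] $\sum_ic_i\psi^\nu_i$ is bounded by an absolute constant.
\item[(iv)] If $\nu$ is an unused outlet, then $|\psi^\nu|=O(R^4)$ near the far end of its segment.
\end{itemize}
\end{lemma}

\begin{proof}
The first statement is \eqref{det}. Clearing denominators in \eqref{partial} shows that $\partial_jD\phi_\nu=f_\nu$. As $D$ turns each diagonal series into a polynomial, $s_\nu$ is supported in a half-infinite tube in direction $\omega$. The equation $\partial_js_\nu=f_\nu$ has only one such solution, which is the series in (i). By \eqref{cone} and \eqref{anti}, a line in any of the five directions contains at most one point of $F_\nu$. So $|s_\nu|\le1$.

Let $K_\nu$ be the image of $K$ under the frame, and let $\chi=\partial_j\phi_\nu$. Here the axial series becomes a polynomial, so $\chi$ is supported in finitely many translates of $-K_\nu$. Series with this property form a ring, in which each $1-z^v$ is inverted by a geometric series along the corresponding edge. Thus $\chi=D^{-1}f_\nu$. The four vectors $v$ sum to zero, so at least one edge has direction $-v$, and its series has no constant term. Therefore
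$$\operatorname{supp}\chi\subset F_\nu-(K_\nu\setminus\{0\}).$$
Since $\psi^\nu_j=-\partial_j\chi$ and $\omega\in K_\nu$, a common point of the supports in (ii) would give two points of $F_\nu$ with difference in $K_\nu\setminus\{0\}$. This contradicts \eqref{anti}.

By \eqref{sigma}, the function in (iii) is $-\frac12\big(c_js_\nu+\sum_vv_j(1-z^v)^{-1}f_\nu\big)$. Each $(1-z^v)^{-1}f_\nu$ is bounded by one, for the same reason as $s_\nu$.

Far along the ray, $\psi^\nu$ and $s_\nu$ agree with functions $\beta$ and $s$ which are invariant under $z_j^2$ and have finite cross-section. Moreover $\beta_j=0$, as $\chi$ vanishes there. The equation $\cM\beta=se_j$ then reads $\beta_k=-z_j\beta_i$ and
$$s=(c_k-z_jc_i)\beta_i=z_k^{-1}(1-z_iz_jz_k)(1-z_i^{-1}z_jz_k)\,\beta_i .$$
By Proposition~\ref{mix}(c),
$$s=\big(1-(z_iz_jz_k)^{n}\big)\big(1-(z_i^{-1}z_jz_k)^{n'}\big)\,\tilde s,$$
with $n,n'=O(R^2)$ and $|\tilde s|\le1$. The factors in the first formula act injectively on functions of finite cross-section. Cancelling them gives $|\beta_i|\le|nn'|$.
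\end{proof}

\emph{Gluing.} Let $\nu,\nu'$ be joined by a segment in direction $d$. The rational function
$$\frac{\bm_jf_\nu}{\partial_jD}+\frac{\bm_{j'}f_{\nu'}}{\partial_{j'}D}$$
has no pole along $z^d=1$. This follows from \eqref{link} for an axial segment, and from \eqref{rank} and \eqref{edge} for an edge. By \eqref{partial}, it means that $\bm_jq_{\nu,d}\equiv\bm_{j'}q_{\nu',-d}$ modulo $1-z^d$. So the periodic function
$$\beta^{\nu\nu'}=\bm_jq_{\nu,d}\sum_{n\in\Z}z^{nd}$$
is the same for both ends of the segment. Put
$$\psi=\sum_\nu\psi^\nu-\sum_{\{\nu,\nu'\}}\beta^{\nu\nu'},$$
where the second sum runs over the segments joining two nodes. The three series belonging to a segment cancel beyond its ends. Finally, cut $\psi$ off at a plane across the far end of the segment of each unused outlet. Then $\psi$ is supported within distance $o(L)$ of the network.

By Lemma~\ref{embed}, away from the cuts $\psi$ has one of two local forms. Near a node or an axial segment it equals a single $\psi^\nu$. Elsewhere it is a sum of boundedly many $\beta^{\nu\nu'}$ belonging to edges, each of which agrees locally with $\psi^\nu$ at a place where $s_\nu=0$. Lemma~\ref{node} therefore shows that, away from the cuts,
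$$\Psi\cdot(A-2)\Psi=0\qquad\text{and}\qquad|(A-2)\Psi|\lesssim1 .$$
There are $O(L^2)$ sites next to the cuts, where both functions are $O(R^4)$. Let $\cF$ be the set where $\Psi\ne0$ and $(A-2)\Psi=0$. As $N\ge4$,
\begin{equation}\label{loss}
\sum_{x\notin\cF}\Big(|\Psi(x)|^2+|(A-2)\Psi(x)|^2\Big)\lesssim L^3+L^2R^8\lesssim L^3 .
\end{equation}

\smallskip
\emph{The norm.} Near the middle of the segment at the root inlet we have $\cM\psi=s_\nu e_1$. By Proposition~\ref{mix}(d) and Lemma~\ref{node}(i), there is a ball of radius $c\ell$ in which $s_\nu$ has constant sign, and whose concentric ball of half the radius carries $\gtrsim R^{2N}\ell$ points of its support. Let $\theta\ge0$ be supported in the first ball and equal to one on the second, with second derivatives $O(\ell^{-2})$. Let $\vartheta=(\theta,-\theta,0)$, each component restricted to its coset. Then
$$\cM\vartheta=\big((2-c_3)\theta,\ (c_3-2)\theta,\ (c_2-c_1)\theta\big),$$
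so $\|\cM\vartheta\|\lesssim\ell^{-1/2}$. Hence
$$R^{2N}\ell\lesssim|\langle\cM\psi,\vartheta\rangle|=|\langle\psi,\cM\vartheta\rangle|\lesssim\ell^{-1/2}\|\Psi\|,$$
and $\|\Psi\|^2\gtrsim R^{4N}\ell^3\ge R^{7N}$.

After normalising $\Psi$, the sum \eqref{loss} is $O(L^{-4+28/(N+4)})$, and the support has radius $O(L)$. Since $N$ is arbitrary and consecutive values of $L=R^{N+4}$ have bounded ratio, Theorem~\ref{dark} follows.\qed

\subsection{Proof of the almost sure asymptotics}\label{pfsurely}

Apply Proposition~\ref{decay} with $\delta=(C\log n)^{-2/3}$ and $C$ large. The Borel--Cantelli lemma gives $\tau_n=O((\log n)^{4/3})$ almost surely.

For the converse let $L=\lfloor(c\log n)^{1/3}\rfloor$ with $c$ small. For large $n$, the box $B_n$ contains $n^2$ disjoint translates of $B_{L+1}$. Each carries the arrangement of Lemma~\ref{large} with probability at least $1/n$. So, almost surely, one of them does for all large $n$. Since $\|e^{-itH_n}\|\le2^{-\lfloor t/\tau_n\rfloor}$, the operator $H_n-2$ is invertible and
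$$cL^{4-\eps}\le\|(H_n-2)^{-1}\|\le\int_0^\infty\|e^{-itH_n}\|\,dt\le2\tau_n .$$
This proves Theorem~\ref{surely}.\qed

\subsection{Proof of the asymptotics of the mean}\label{pfmain}

The upper bound follows from \eqref{speed} and Proposition~\ref{decay}, with $n=\lceil C_0t\rceil$ and $\delta=t^{-2/7}$, because then $\delta^2t=\delta^{-3/2}=t^{3/7}$.

For the lower bound, \eqref{speed} allows us to work on a torus $\mathbb T$ of side $O(t)$. Let $L=\lceil t^{1/7}\rceil$ and $r=L^{-4+2\eps}$, with $\eps$ small, and fix the traps outside $B_{L+1}$. For large $t$ the conclusions of Lemmas~\ref{large} and~\ref{small} are incompatible. So some arrangement in $B_{L+1}$ gives $H$ an eigenvalue within distance $r$ of $2$, and then $\|e^{-itH}\|\ge e^{-rt}$. This arrangement has conditional probability at least $e^{-CL^3}$. By translation invariance,
$$\E\|e^{-itH}\one_0\|^2=\frac1{|\mathbb T|}\,\E\sum_{x\in\mathbb T}\|e^{-itH}\one_x\|^2\ge\frac1{|\mathbb T|}\,\E\|e^{-itH}\|^2\ge\frac{e^{-CL^3-2rt}}{|\mathbb T|}.$$
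As $CL^3+2rt=O(t^{3/7+2\eps/7})$, Theorem~\ref{main} is proved.\qed

\section{Concluding remarks}

We have identified the exponent, but not the exact order of $-\log\E U(t)$. The size of our tree grows quickly as $\eps$ decreases, and we do not know whether Theorem~\ref{dark} holds with $CL^{-4}$ on the right. The constants in the construction are so large that \eqref{pred} may well describe all times accessible to simulation.

Theorem~\ref{surely} suggests that, for a fixed typical environment, $-\log U(t)$ grows like $t(\log t)^{-4/3+o(1)}$. We have not proved this. It would require a lower bound on the amplitude with which a particle started at the origin enters a distant dark state.

Finally, Lemma~\ref{small} does not say which arrangement carries the slow eigenvalue. What the traps typically look like around a particle that has survived for a long time remains open.

\end{document}
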